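\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\P{\mathbb{P}}
\def\om{\omega}\def\Om{\Omega}\def\ep{\varepsilon}\def\vp{\varphi}
\def\NA{\mathrm{NA}}\def\ord{\mathrm{ord}}\def\DF{\mathrm{DF}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cE{\mathcal{E}}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}

\title{The extremal K\"ahler classes of blow-ups of parabolic ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the iterated blow-up of a ruled surface $\P(\mathcal O\oplus L)$ encoded by a parabolic structure on its zero and infinity sections. When the base has positive genus, we prove that a K\"ahler class contains an extremal metric if and only if an explicit piecewise quartic function of one variable is positive. The line bundle, the weights and the class are arbitrary. We also construct such a surface with a relatively K-polystable polarization that contains no extremal metric. Hence the Yau--Tian--Donaldson--Sz\'ekelyhidi conjecture fails in dimension two.
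\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler metric is extremal when the gradient of its scalar curvature is a holomorphic vector field. The conjecture of Yau, Tian and Donaldson, in the form given by Sz\'ekelyhidi \cite{s1}, predicts that a polarization contains such a metric exactly when it is relatively K-polystable. Existence implies stability \cite{ss}. The converse holds for a uniform version of stability, by work of Li \cite{li}, Boucksom and Jonsson \cite{bj} and Trusiani \cite{tr}. Without uniformity it fails on a fivefold found by Liu \cite{liu}. Uniform stability is an inequality over all test configurations, and it remains difficult to decide for a given class.

On a minimal ruled surface $\P(\mathcal O\oplus L)$ the answer is explicit: a class is extremal if and only if a certain polynomial is positive \cite{tf,s1,acgt}. The blow-ups encoded by parabolic structures were introduced by Rollin and Singer \cite{rs}. Tipler \cite{ti} obtained extremal metrics of non-constant scalar curvature on some of them. His main theorem concerns line bundles and weights subject to arithmetic conditions, and K\"ahler classes in which every exceptional curve but one in each fibre is very small. Rollin \cite{ro} treated polystable structures in classes of the same kind, and the blow-up theorem of \cite{aps} gives classes in which all exceptional curves are small. These results are perturbative. Here we deal with the whole K\"ahler cone.

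\smallskip
We first fix the notation. Let $M\to\Sigma$ be a geometrically ruled surface over a curve of genus $g$. A parabolic structure $\mathcal P$ consists of finitely many marked points of $M$, in distinct fibres, with rational weights in $(0,1)$. To obtain $Bl(M,\mathcal P)$, one blows up each marked point, then the node of the resulting fibre, and then repeatedly one of the two nodes on the last exceptional curve, as prescribed by the continued fraction of the weight \cite{rs,ti}. The fibre becomes a chain with a single $(-1)$-curve, whose multiplicity is the denominator of the weight.

\begin{dfn}
We call $X=Bl(M,\mathcal P)$ \emph{split} if $M=\P(\mathcal O\oplus L)$ and every marked point lies on the zero or the infinity section. We always assume that there is at least one marked point, and at least three if $g=0$. The proper transforms of the two sections are denoted by $S_0$ and $S_\infty$.
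\end{dfn}

Let $\Om$ be a K\"ahler class on a split surface, and let $\ell$ be its degree on a fibre. Write the fibre over $p\in\Sigma$ as $\sum q_iC_i$, with the components ordered from $S_0$ to $S_\infty$. Cut $[0,\ell]$ into consecutive intervals of lengths $q_i\,\Om\cdot C_i$, and set $q_p(x)=q_i$ on the $i$-th one. Put
$$\chi(x)=2-2g-\sum_p\Big(1-\frac1{q_p(x)}\Big).$$
Let $V$ be the continuous piecewise affine function with $V(0)=\Om\cdot S_0$ and $V'(0)=-S_0^2$ whose slope drops by $1/(q_iq_{i+1})$ at each cut of each fibre. It is concave and positive, and $V(\ell)=\Om\cdot S_\infty$.

\begin{dfn}
There are a unique affine function $A$ and a unique $C^1$ function $F$ on $[0,\ell]$ such that
\begin{equation}\label{ode}
F''=\chi-AV,\qquad F(0)=F(\ell)=0,\qquad F'(0)=V(0),\quad F'(\ell)=-V(\ell).
\end{equation}
We call $F$ the \emph{extremal function} of $\Om$. It is piecewise polynomial of degree at most four.
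\end{dfn}

\begin{theointro}\label{A}
Let $X=Bl(M,\mathcal P)$ be split, with $g\geq1$. A K\"ahler class on $X$, rational or not, contains an extremal metric if and only if its extremal function is positive on $(0,\ell)$. The scalar curvature of this metric is constant if and only if $A$ is constant.
\end{theointro}

\begin{rmk}
If $g\geq 1$, an extremal metric of non-constant scalar curvature on $Bl(M,\mathcal P)$ forces the surface to be split \cite[Section 4]{ti}. So in positive genus Theorem~\ref{A} finds all parabolic blow-ups, and all classes on them, that carry such a metric.
\end{rmk}

Let $F_*$ be the smallest continuous function $F_*\geq0$ on $[0,\ell]$ with $F_*''\leq-AV$; a formula is given in Section~\ref{min}. Theorem~\ref{A} will follow from a statement valid in every genus.

\begin{theointro}\label{B}
Let $\Om$ be a K\"ahler class on a split surface. If $\Om$ contains an extremal metric, then $F>0$ on $(0,\ell)$. Conversely, $\Om$ contains an extremal metric if
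\begin{equation}\label{S}
F-F_*\geq\delta\, x(\ell-x)\quad\text{for some }\delta>0.
\end{equation}
\end{theointro}

Call a class an \emph{orbifold class} if it is positive on $S_0$, $S_\infty$ and the $(-1)$-curves of the singular fibres, and zero on the other components of these fibres. Then $V$ is affine, $\chi$ is the constant $\chi^{orb}$ of \cite{ti}, and $F$ is a polynomial. The next result contains the two main existence theorems of \cite{ti}, with no condition on $L$ or on the numerators of the weights.

\begin{theointro}\label{C}
Let $X$ be split with $\chi^{orb}<0$, which is automatic if $g\geq1$.
\begin{enumerate}
\item Let $\Om_0$ be an orbifold class. If its polynomial $F$ is positive on $(0,\ell)$, all K\"ahler classes near $\Om_0$ contain extremal metrics. Their scalar curvature is non-constant if $\mathcal P$ is unstable. If $F$ takes a negative value, no class near $\Om_0$ contains an extremal metric.
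\item There is a constant $C(X)$ such that $F>0$ on $(0,\ell)$ for all K\"ahler or orbifold classes with $\Om\cdot S_0\geq C(X)\,\ell$. If $g\geq1$, all such K\"ahler classes are thus extremal, whatever the relative sizes of the exceptional curves.
\end{enumerate}
\end{theointro}

\begin{rmk}
In genus zero we do not obtain a necessary and sufficient condition. The positivity of $F$ is not sufficient there: Theorem~\ref{A} fails on every split surface with $g=0$ (Section~\ref{zero}).
\end{rmk}

\subsection{Example}
The function $F$ may touch zero at a single irrational point, which no test configuration detects.

\begin{theointro}\label{D}
There is a split surface over an elliptic curve, with all weights equal to $\frac12$, and a polarization on it which is K-polystable relative to a maximal torus but contains no extremal metric.
\end{theointro}

The idea of using an irrational double root is due to Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{acgt}, who worked in higher dimension and with a special family of degenerations. We control all equivariant test configurations. To our knowledge this is the first counterexample to the relative conjecture on a surface, which is the lowest possible dimension.

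\subsection{Strategy}
We use no gluing. The necessity of $F>0$ comes from LeBrun's description of circle-invariant metrics \cite{lb}. For sufficiency we describe test configurations by convex functions on a union of polygons, in the spirit of \cite{do} for toric varieties and of \cite{is,ll} in complexity one. The main step is to bound the resulting functional from below (Proposition~\ref{key}). As in \cite{do}, this is done by integrating by parts against a positive semidefinite matrix. The new point is the construction of that matrix, which uses the slopes occurring in a parabolic fibre. Existence then follows from \cite{bj,tr,he}, together with an approximation argument for irrational classes. Theorem~\ref{D} does not depend on these existence results.

\subsection{Plan of the paper}
Section~\ref{circle} proves the necessary condition. Test configurations are described in Section~\ref{tc} and estimated in Section~\ref{stab}. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{exist}, and Theorem~\ref{C} in Section~\ref{appl}. The last section contains the examples. Until then we rescale $\Om$ so that $\ell=1$.

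\section{The circle action and the extremal function}\label{circle}

Let $T$ be the circle rotating the fibres, with generator $\xi$. The group $\mathrm{Aut}^0(X)$ acts trivially on $\Sigma$, so $T$ is a maximal compact torus in it. Every curve degenerates under $T_\C$ to a sum of invariant curves. By Kleiman's criterion, a class is therefore K\"ahler if and only if it is positive on $S_0$, $S_\infty$ and all components of fibres.

Let $\om\in2\pi\Om$ be a $T$-invariant K\"ahler form. Let $s=\mathrm{tr}_\om\mathrm{Ric}(\om)$, which is half the Riemannian scalar curvature, and let $x:X\to[0,1]$ be the moment map vanishing on $S_0$. The reduced space $(\Sigma_x,\om_x)$ at a regular value is $\Sigma$ with orbifold points of orders $q_p(x)$. Its Euler characteristic is $\chi(x)$, and its area is $2\pi V(x)$ by the Duistermaat--Heckman formula.

\begin{prop}\label{nec}
The function $A(x)$ is the $L^2$ projection of $s$ on the affine functions of $x$. If $\Om$ contains an extremal metric, then $F>0$ on $(0,1)$.
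\end{prop}

\begin{proof}
Set $F_\om(x)=\frac1{4\pi}\int_{\Sigma_x}|\xi|^2\om_x$. Where the action is free, the metric and its curvature are locally given by \cite{lb}
$$We^v|dz|^2+Wdx^2+W^{-1}\theta^2,\qquad 2s=-\frac{\Delta_zv+(e^v)_{xx}}{We^v},$$
with $W^{-1}=|\xi|^2$. Integrate the second formula over $\Sigma_x$, and apply Gauss--Bonnet to the orbifold metric $e^v|dz|^2$. At regular values this gives $F_\om''=\chi-\bar sV$, where $\bar s(x)$ is the mean of $s$ on $\Sigma_x$.

The divergence theorem gives $F_\om'=\frac1{4\pi}\int_{\Sigma_x}(\Delta x)\,\om_x$. This is continuous across the interior critical values, because the part of $\Sigma_x$ close to an isolated fixed point has small area. Since $\Delta x=2$ on $S_0$ and $\Delta x=-2$ on $S_\infty$, the function $F_\om$ satisfies the boundary conditions of \eqref{ode}. Hence $(\bar s-A)V=(F-F_\om)''$ is orthogonal to affine functions, which is the first claim.

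By Calabi's theorem \cite{ca}, an extremal metric can be moved by an automorphism so that it is $T$-invariant with $s$ affine in $x$. Then $s=A(x)$, and $F=F_\om>0$.
\end{proof}

\section{Test configurations}\label{tc}

In this section $\Om$ is rational.

\subsection{The section ring}
Choose a rational function $\zeta$ of weight one for $T$, with a simple zero along $S_0$ and a simple pole along $S_\infty$. For a component $C$ of a fibre, let $q_C$ be its multiplicity and $n_C=\ord_C\zeta$. Represent $\Om$ by $D=S_\infty+\sum d_CC$, and put
$$\psi_p(x)=\min_{C\text{ over }p}\frac{d_C+n_Cx}{q_C}.$$
For $k$ sufficiently divisible, computing orders along the invariant curves gives
$$H^0(X,kD)=\bigoplus_{m=0}^kH^0\Big(\Sigma,\sum_p\lfloor k\psi_p(m/k)\rfloor p\Big)\zeta^m.$$
Adjacent components satisfy $n_iq_{i+1}-n_{i+1}q_i=1$. With the relation $q_{i-1}+q_{i+1}=-q_iC_i^2$, this shows that the minimum is attained by $C_i$ on the $i$-th interval of the introduction. Intersecting $D$ and $\mathrm{div}\,\zeta$ with $S_0$ then gives $\sum_p\psi_p=V$.

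\begin{lemma}\label{slope}
For each $p$ there is a slope $\alpha$ of $\psi_p$ such that $|\psi_p'-\alpha|\leq1/q_p$ on $[0,1]$.
\end{lemma}

\begin{proof}
For a smooth fibre $\psi_p$ is affine. Otherwise let $(q,n)$ be the vector $(q_C,n_C)$ of the $(-1)$-curve, and take $\alpha=n/q$. Blowing up a node creates the sum of the two adjacent vectors. The cones spanned by the pairs of vectors at the successive centres are nested. Every other component $C$ passes through one of these centres, say $C\cap C'$. So $(q,n)=i(q_C,n_C)+j(q_{C'},n_{C'})$ with integers $i,j\geq0$, and $|qn_C-nq_C|=j\leq q$.
\end{proof}

\subsection{The Donaldson--Futaki invariant}
Test configurations are assumed normal, ample and $T$-equivariant. Let $\DF_T$ be the Donaldson--Futaki invariant relative to $T$ \cite{s1}, normalized as in \cite{bhj}. Relative K-polystability means that $\DF_T\geq0$, with equality only for products.

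Let $\cM^\NA$ be the homogeneous version of $\DF_T$. It is $d^{-1}\DF_T$ of the normalized base change of sufficiently divisible order $d$. One has $\DF_T\geq\cM^\NA$, with equality exactly when the central fibre is reduced \cite{bhj}. The norm $J^\NA$ is the maximum minus the mean of the limiting distribution of weights, and $J_T^\NA$ is its infimum over twists by $\R\xi$.

Let $P_p=\{(x,y):0\leq x\leq1,\ y\geq-\psi_p(x)\}$. Give $\partial P_p$ the measure $d\sigma$ equal to $dy$ on the vertical sides and to $dx/q_p(x)$ on the bottom. Second derivatives of piecewise affine functions are regarded as measures on $(0,1)$.

\begin{prop}\label{df}
To a test configuration one can attach a rational piecewise affine convex function $u$ on $[0,1]$, and compactly supported functions $h_p\geq0$ on $P_p$, almost all zero, with the following properties.
\begin{enumerate}
\item The function $u(x)+h_p(x,y)$ is the maximum of $u(x)$ and finitely many affine functions strictly decreasing in $y$.
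\item The lengths $w_p(x)$ of the intervals $\{y:h_p(x,y)>0\}$ satisfy $\sum_pw_p\leq V$.
\item One has $\cM^\NA=\cL/\int V$, where
\begin{equation}\label{L}
\cL=\int_0^1Fu''+\sum_p\Big(\int_{\partial P_p}h_p\,d\sigma-\int_{P_p}Ah_p\Big).
\end{equation}
\item One has $J^\NA=\big(\int uV+\sum\int_{P_p}h_p\big)/\int V-\min u$. Twisting adds a linear function to $u$ and leaves the $h_p$ unchanged.
\item If the central fibre is reduced, $u$ is affine and all $h_p$ vanish, then the configuration is a product.
\end{enumerate}
\end{prop}

\begin{proof}
A base change of order $d$ will multiply $u$ and the $h_p$ by $d$, so we may assume that the central fibre is reduced. The configuration is determined by a $T$-invariant filtration of the section ring. By \cite[Section 5]{bhj}, the filtration is defined by finitely many integer-valued valuations $v_i$, possibly trivial: a section $\tau$ of $kD$ has weight $\min_i(v_i(\tau)+kc_i)$. On $\C(\Sigma)$ the valuation $v_i$ is $r_i\ord_{p_i}$, with $r_i\geq0$. Hence the weight of $f\zeta^m$ is
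$$-k\max_i\lambda_i\Big(\frac mk,\frac{\ord_{p_i}f}k\Big),\qquad\lambda_i(x,y)=-(r_iy+n_ix+c_i'),$$
for some integers $n_i$ and rationals $c_i'$. Let $I_p$ be the set of $i$ with $r_i>0$ and $p_i=p$. Define
\begin{align*}
\Psi_p(x,t)&=\min\Big\{\psi_p(x),\ \min_{i\in I_p}\frac{t+n_ix+c_i'}{r_i}\Big\},\\
u(x)&=\min\Big\{t:\ t\geq\lambda_i(x)\text{ whenever }r_i=0,\ \text{and }\sum_p\Psi_p(x,t)\geq0\Big\},\\
h_p&=\max_{i\in I_p}(\lambda_i-u)_+.
\end{align*}
The $\Psi_p$ are concave, so $u$ is convex. Property (1) is clear. Property (2) follows from $w_p(x)=\psi_p(x)-\Psi_p(x,u(x))$.

Let $x=m/k$. The sections $f\zeta^m$ of weight at least $-kt$ form the zero space if $t<u(x)$, and the space $H^0(\Sigma,\sum\lfloor k\Psi_p(x,t)\rfloor p)\zeta^m$ if $t\geq u(x)$. If all $h_p$ vanish, the latter space is the whole eigenspace. If moreover $u$ is affine, it is one of the $\lambda_i$. The filtration then comes from a one-parameter subgroup of $T_\C$, which proves (5).

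After a further base change, $u$ has integer slopes. The function $\sum\Psi_p(x,\cdot)$ is concave, is nonnegative at $u(x)$, and equals $V(x)>0$ for large $t$. So for each $m$, Riemann--Roch gives the exact dimension of these spaces for all $kt\in\Z$ with $t\geq u(x)$, apart from a bounded number of values where the error is bounded. Let $N_m$ be the dimension of the $m$-th eigenspace and $W_m$ its total weight. Summing the codimensions over $t$ gives
$$-W_m=k\,u(x)N_m+k\sum_p\ \sum_{j\in\Z,\ j\geq-k\psi_p(x)}h_p(x,j/k)+O(1).$$
Here $N_m=kV(x)+1-g-\sum_p\{k\psi_p(x)\}$, and the fractional part $\{k\psi_p\}$ has mean $\frac12(1-1/q_p)$ over each period in $m$. The two-term lattice point expansion \cite[Section 4]{do} now gives
$$-\sum_mW_m=k^3\mathcal I(1)+\tfrac12k^2\mathcal B+O(k),\qquad-\sum_m\frac mkW_m=k^3\mathcal I(x)+O(k^2),$$
where, for $a$ affine in $x$,
\begin{align*}
\mathcal I(a)&=\int auV+\sum_p\int_{P_p}ah_p,\\
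\mathcal B&=u(0)V(0)+u(1)V(1)+\int\chi u+\sum_p\int_{\partial P_p}h_p\,d\sigma.
\end{align*}
The same expansions with $u$ affine and $h_p=0$ compute the Hilbert polynomial and the Futaki invariant of $T$. By \eqref{ode}, $\mathcal B=\mathcal I(A)$ in that case. Removing the component along $T$ therefore leaves $\DF_T=(\mathcal B-\mathcal I(A))/\int V$. Two integrations by parts turn this into (3). The leading terms give (4).
\end{proof}

\section{Stability}\label{stab}

In Sections~\ref{min} and~\ref{poly}, $V$ is any positive concave piecewise affine function on $[0,1]$, and $A$ is any affine function.

\subsection{Minimal supersolutions}\label{min}
Fix $\Phi$ with $\Phi''=-AV$. For an interval $J=[a,e]\subset[0,1]$, let $G_J$ be $\Phi$ minus its convex envelope on $J$. It is the smallest nonnegative continuous function on $J$ with $G_J''\leq-AV$. It vanishes at $a$ and $e$, it increases with $J$, and its derivative has bounded variation. For the data of a K\"ahler class, $F_*=G_{[0,1]}$.

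Define
$$\Phi_-(a,e)=\frac1{e-a}\int_a^e(e-x)AV,\qquad\Phi_+(a,e)=\frac1{e-a}\int_a^e(x-a)AV.$$
The slope of the envelope at an endpoint is an extremum of difference quotients, so
$$G_J'(a)=\sup_{a<t\leq e}\Phi_-(a,t),\qquad-G_J'(e)=\sup_{a\leq t<e}\Phi_+(t,e).$$

\begin{lemma}\label{flux}
If the inequalities
\begin{equation}\label{fl}
G_J'(a)\leq V(a),\qquad-G_J'(e)\leq V(e)
\end{equation}
hold for $J=[0,1]$, then they hold for every $J=[a,e]\subset[0,1]$.
\end{lemma}

\begin{proof}
We know that $\Phi_-(0,e)\leq V(0)$ and $\Phi_+(a,1)\leq V(1)$ for all $a$ and $e$. We must show that $\Phi_-(a,e)\leq V(a)$ and $\Phi_+(a,e)\leq V(e)$. Replacing $x$ by $1-x$ if necessary, assume that $A$ is nondecreasing.

For fixed $a$, the function $e\mapsto(e-a)(V(e)-\Phi_+(a,e))$ has derivative
$$(e-a)V(e)\Big(\frac1{e-a}+\frac{V'(e)}{V(e)}-A(e)\Big).$$
The bracket is decreasing, so the function first increases and then possibly decreases. It is zero at $a$ and nonnegative at $1$, hence nonnegative. This is the bound on $\Phi_+$.

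Suppose now that the maximum $\mu$ of $\Phi_-(a,e)/V(a)$ exceeds $1$, and consider a point $(a,e)$ where it is attained. Then $0<a<e$. As $A$ is nondecreasing and $\Phi_-(a,e)>0$, we have $\Phi_+(a,e)>0$. Since $\partial_e\Phi_-=\Phi_+/(e-a)$, it follows that $e=1$. The function $t\mapsto(1-t)(\mu V(t)-\Phi_-(t,1))$ has a minimum, equal to zero, at $a$. By concavity $V$ is then differentiable at $a$, and
$$(1-a)\Big(\frac{V'(a)}{V(a)}+\frac{A(a)}\mu\Big)=1.$$
Put $x=a+(1-a)z$, $B(z)=(1-a)A(x)/\mu$ and $v(z)=V(x)/V(a)$. Write $B_0=B(0)$ and $B_1=B(1)$. We have
$$\int_0^1(1-z)Bv\,dz=1,\qquad v(0)=1,\qquad v'(0)=1-B_0.$$
Let $c\in[0,1)$ be the first point where $B\geq0$. The tangent $v^+$ of $v$ at $0$ takes the value $t=2-B_0>0$ at $z=1$. The ratio $v/v^+\leq1$ is nonincreasing, so $Bv\leq\frac{v(c)}{v^+(c)}Bv^+$. Therefore
$$1\leq\int_0^1(1-z)Bv^+dz=\frac{(3+t)B_0+(1+t)B_1}{12}.$$
This says that $B_1\geq(6+t+t^2)/(1+t)$, whence
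$$B_0+B_1\geq\frac{8+2t}{1+t}>0,\qquad B_0+3B_1\geq2(1+t)+\frac{18}{1+t}\geq12.$$
Let $v^-$ be the affine function equal to $v$ at $c$ and at $1$. By concavity $Bv\geq Bv^-$ and $v^-(0)\geq1$. So
$$\int_0^1zBv\,dz\geq\frac{(B_0+B_1)v^-(0)+(B_0+3B_1)v(1)}{12}>v(1).$$
That is, $\Phi_+(a,1)>\mu V(1)$, a contradiction.
\end{proof}

\subsection{An inequality on one polygon}\label{poly}
Assume \eqref{fl}. Let $b$ be a convex piecewise affine function on $[0,1]$ with minimum $0$, attained on a nontrivial interval. For $y\geq0$ let $J_y=\{b\leq y\}$. Define
$$H_y=G_{J_y}/V\ \text{ on }J_y,\qquad H_y=0\ \text{ elsewhere},\qquad K(x,Y)=\int_0^YH_y(x)\,dy.$$
Then $H_y(x)$ is nonnegative and nondecreasing in $y$, and for $Y\geq b(x)$
\begin{equation}\label{K}
K(x,Y)\leq(Y-b(x))\,G_{[0,1]}(x)/V(x).
\end{equation}

\begin{lemma}\label{hardy}
Let $Y\geq b$ be continuous and piecewise affine, and let $w=Y-b$. Then
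$$Q(Y):=\int_0^1w|b'|+\frac{w(0)^2+w(1)^2}2-\frac12\int_0^1Aw^2\ \geq\ \int_0^1K(x,Y(x))\,Y''.$$
\end{lemma}

\begin{proof}
Let $\kappa=V'/V$. Fix $y$, and write $J_y=[a,e]$, $G=G_{J_y}$ and $H=H_y$. Consider
$$\beta=H'+2\kappa H=G'/V+GV'/V^2.$$
As measures on $(a,e)$,
$$\beta'=G''/V+GV''/V^2-2\kappa^2H\leq-A-2\kappa^2H.$$
By Lemma~\ref{flux}, $\beta(a)\leq1$ and $\beta(e)\geq-1$. Let $\gamma\geq0$ be continuous and piecewise affine. Integrating $\beta\gamma'$ by parts, and then $H'\gamma'$, we get
$$\gamma(a)+\gamma(e)-\int_a^eA\gamma\ \geq\ \int_a^e(2\kappa^2H\gamma-\beta\gamma')=\int_a^e(2\kappa^2H\gamma-2\kappa H\gamma')+\int_a^eH\gamma''.$$
Take $\gamma=(Y-y)_+$ and integrate over $y\geq0$. The left side gives $Q(Y)$. For all but finitely many $y$, the measure $\gamma''$ is $1_{Y>y}Y''$ plus masses $|Y'|$ at the points where $Y=y$. So the right side gives
$$\int_0^1\Big(2\kappa^2\widehat K-2\kappa KY'+H_YY'^2\Big)dx+\int_0^1KY''.$$
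Here $\widehat K(x,Y)=\int_0^YK(x,y)\,dy$, and $H$, $K$, $\widehat K$ are evaluated at $(x,Y(x))$. The monotonicity of $H_y$ yields
$$K(x,Y)^2=2\int_0^YH_y(x)K(x,y)\,dy\leq2H_Y(x)\widehat K(x,Y).$$
Hence the first integrand is nonnegative.
\end{proof}

\begin{prop}\label{key}
Assume that \eqref{fl} holds for $J=[0,1]$. The functions $u$, $h_p$ and $w_p$ of Proposition~\ref{df} satisfy
$$\int_{\partial P_p}h_p\,d\sigma-\int_{P_p}Ah_p\ \geq\ -\int_0^1\frac{w_p}V\,G_{[0,1]}\,u''.$$
\end{prop}

\begin{proof}
By Lemma~\ref{slope}, a shear $y\mapsto y+\alpha x+\mathrm{const}$ takes $P_p$ to $\{y\geq b(x)\}$, where $b$ is as above and $d\sigma\geq|b'|\,dx$ on the bottom.

Let $f=u+h_p$. List the possible values of $-\partial_yf$ as $0=r_0<r_1<\dots<r_N$, and put $\rho_j=r_j-r_{j-1}$. Let $Y_j(x)$ be the least $y\geq b(x)$ at which the right derivative of $f(x,\cdot)$ exceeds $-r_j$. It is the larger of $b(x)$ and the point where the pieces of $f$ with $-\partial_yf\geq r_j$ are overtaken by the others. So $Y_j$ is continuous and piecewise affine. Moreover
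$$h_p=\sum_{j=1}^N\rho_j(Y_j-y)_+,\qquad b+w_p=Y_1\geq\dots\geq Y_N\geq Y_{N+1}:=b.$$
The functions
$$u_j(x):=\min_{y\geq b(x)}\big(f(x,y)+r_jy\big)=u(x)+\sum_{i\leq j}\rho_iY_i(x)$$
are convex, being partial minima of convex functions on a convex set. Write $K_j=K(x,Y_j(x))$, so that $K_1\geq\dots\geq K_{N+1}=0$. Lemma~\ref{hardy} and summation by parts give
\begin{align*}
\int_{\partial P_p}h_p\,d\sigma-\int_{P_p}Ah_p&\geq\sum_j\rho_jQ(Y_j)\geq\sum_j\int K_j(u_j''-u_{j-1}'')\\
&=-\int K_1u''+\sum_j\int(K_j-K_{j+1})u_j''\geq-\int K_1u''.
\end{align*}
We conclude by \eqref{K}.
\end{proof}

\subsection{Uniform stability}
Let $\Gamma[\phi]$ be the solution of $\Gamma''=-\phi$ vanishing at $0$ and $1$. It satisfies $|\Gamma[\phi]|\leq\|\phi\|_{L^1}x(1-x)$. We have $F=\Gamma[AV-\chi]$. By minimality, changing $AV$ by $\phi$ changes $G_{[0,1]}$ by at most $\Gamma[|\phi|]$. Finally $A$, $V$ and $\chi$ depend continuously on the class in $L^1$, also at orbifold classes. It follows that \eqref{S} is an open condition, with a locally uniform $\delta$.

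\begin{prop}\label{unif}
If a K\"ahler class $\Om$ satisfies \eqref{S}, there is $\delta'>0$ such that $\cM^\NA\geq\delta'J_T^\NA$ for all test configurations of all rational classes close to $\Om$.
\end{prop}

\begin{proof}
Let $G$ be the function $G_{[0,1]}$ formed with $A+\ep$ in place of $A$. For a fixed small $\ep>0$ and all classes close to $\Om$, we have $0\leq G\leq F-\frac\delta2x(1-x)$. The boundary conditions in \eqref{ode} then give \eqref{fl}. Apply Proposition~\ref{key} with $A+\ep$, sum over $p$, and use $\sum w_p\leq V$:
$$\cL\geq\int(F-G)u''+\ep\sum_p\int_{P_p}h_p\geq\frac\delta2\int x(1-x)u''+\ep\sum_p\int_{P_p}h_p.$$
After twisting and adding a constant, we may assume $u\geq u(\frac12)=0$. Then $\int u\leq\int x(1-x)u''$, and Proposition~\ref{df}(4) gives the result.
\end{proof}

\section{Extremal metrics}\label{exist}

Fix an invariant K\"ahler form $\om\in2\pi\Om$. For an invariant potential $\vp$, let $\om_\vp=\om+dd^c\vp$, with moment map $x_\vp\in[0,1]$ and normalized volume form $\mu_\vp=\om_\vp^2/\int\om^2$. Let $I$ and $J$ be Aubin's functionals, and let $J_T$ be the infimum of $J$ on a $T_\C$-orbit.

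By Proposition~\ref{nec} and the Chen--Tian formula, the relative Mabuchi functional is
$$\cM(\vp)=\int\log\frac{\mu_\vp}{\mu_0}\,\mu_\vp+\cE(\vp),\qquad d\cE_\vp=\nu_\vp:=A(x_\vp)\mu_\vp-\frac{2\,\mathrm{Ric}(\om)\wedge\om_\vp}{\int\om^2}.$$
It is invariant under $T_\C$, and $\nu_\vp$ has total mass zero.

\subsection{Rational classes}
We use two known results.

\begin{theo}\label{ytd}
\begin{enumerate}
\item \cite{cc,he} If $\cM\geq\delta J_T-C$ on invariant potentials for some $\delta>0$, then $\Om$ contains an extremal metric. This holds for any K\"ahler class; see also \cite{jp} for this formulation.
\item \cite{li,bj,tr} There is a universal constant $c_0>0$ with the following property. If $\Om$ is rational and $\cM^\NA\geq\delta J_T^\NA$ for all test configurations, then $\cM\geq c_0\delta J_T-C$ for some $C$.
\end{enumerate}
\end{theo}

Part (2) is \cite[Theorem C]{tr}. The constant is not displayed there, so we recall where it comes from. By the regularization theorem \cite[Corollary A]{tr}, the hypothesis extends with the same $\delta$ to all invariant non-Archimedean potentials of finite energy. By the relative version of \cite[Theorem C]{bj}, every invariant geodesic ray along which $\cM$ has finite slope is directed by such a potential, and the slope is $\cM^\NA$.

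Let $d_T$ be the Darvas distance to the orbit $T_\C\cdot0$, among potentials of zero Monge--Amp\`ere energy. Suppose that $\cM-\delta_1d_T$ is not bounded below. The compactness argument of \cite{li,bj} gives a unit speed ray with $\cM(\vp_t)\leq\delta_1t$ and $d_T(\vp_t)\geq t-1$. Its non-Archimedean potential is at distance at least $1$ from all real product configurations. The Darvas distance and $J$ are comparable, with multiplicative constants depending only on the dimension. So $\delta_1$ is at least a universal multiple of $\delta$, which gives (2).

\subsection{Irrational classes}
The next lemma transfers coercivity between nearby classes. It adapts to the relative functional an idea of Boucksom and Jonsson \cite{bj2}, namely to compare potentials with the same volume form. Primes refer to a second invariant K\"ahler form $\om'$, also with $\ell=1$.

\begin{lemma}\label{transfer}
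There is $c_1>0$, depending only on $\om$, such that the following holds for every $\eta>0$ and every $\om'$ sufficiently $C^2$-close to $\om$. If $\cM'-\delta J_T'$ is bounded below for some $\delta>0$, then so is $\cM-(c_1\delta-\eta)J_T$.
\end{lemma}

\begin{proof}
Let $(1-\ep)\om\leq\om'\leq(1+\ep)\om$. The constants in $\lesssim$ are independent of $\om'$ and of the potentials. We use the following standard facts \cite{bbegz}. The functional $I$ satisfies a quasi-triangle inequality, and $I(\cdot,0)$ is comparable to $J$. For potentials $a_i$ with supremum zero and $1+J(a_i)\leq\Lambda$, the integrals $\int|a_1|\,\om_{a_2}\wedge\om_{a_3}$ and $\int da_1\wedge d^ca_1\wedge\om_{a_2}$ are $\lesssim\Lambda$.

Take $\vp$ with $\sup\vp=0$. By Yau's theorem there is an invariant $\om'$-potential $\vp'$ with $\mu'_{\vp'}=\mu_\vp$ and $\sup\vp'=0$. The entropy terms of $\cM(\vp)$ and $\cM'(\vp')$ differ by a bounded amount. Set $\Lambda=1+J(\vp)$, $\Lambda'=1+J'(\vp')$ and $\psi=(1-\ep)\vp$. Then
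$$\om'_\psi=(1-\ep)\om_\vp+\theta,\qquad0\leq\theta\leq2\ep\om.$$
In particular $J'(\psi)$ is comparable to $J(\vp)$. Moreover $\mu'_\psi=(1-\tau)\mu_\vp+\rho$, where $0\leq\tau\lesssim\ep$ and $0\leq\rho\lesssim\ep\,\om\wedge(\om+\om_\vp)$. Since $\vp'$ and $\psi$ are nonpositive,
$$I'(\vp',\psi)=\int(\vp'-\psi)(\rho-\tau\mu_\vp)\leq\int|\psi|\rho+\tau\int|\vp'|\mu'_{\vp'}\lesssim\ep(\Lambda+\Lambda').$$
For small $\ep$, the quasi-triangle inequality gives $\Lambda\lesssim\Lambda'\lesssim\Lambda$. The map $\vp\mapsto\vp'$ commutes with $T_\C$ at the level of K\"ahler forms, so
\begin{equation}\label{JT}
1+J_T(\vp)\lesssim1+J'_T(\vp').
\end{equation}

We next compare $\cE'(\vp')$ with $\cE'(\psi)$. Let $w=\vp'-\psi$ and $\Theta=\om'_{\vp'}+\om'_\psi$. We have shown that $\int dw\wedge d^cw\wedge\Theta\lesssim\ep\Lambda$. Let $a$ be an $\om'$-potential with $J'(a)\lesssim\Lambda$, and put $\tilde a=a-\frac12(\vp'+\psi)$. Integration by parts and the Cauchy--Schwarz inequality, with $-\Theta\leq dd^cw\leq\Theta$, give
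$$\int dw\wedge d^cw\wedge\om'_a\leq\frac12\int dw\wedge d^cw\wedge\Theta+\Big|\int dw\wedge d^c\tilde a\wedge dd^cw\Big|\lesssim\ep^{1/2}\Lambda.$$
Let $\bar w$ be the mean of $w$, and let $a_1,a_2$ be two such potentials. Write $\om'_{a_1}\wedge\om'_{a_2}=\om'^2+dd^ca_1\wedge\om'_{a_2}+dd^ca_2\wedge\om'$. The Poincar\'e inequality for the first term, and integration by parts for the other two, give
$$\int|w-\bar w|\,\om'_{a_1}\wedge\om'_{a_2}\lesssim\ep^{1/4}\Lambda.$$
The measure $\nu'_a$ has mass zero and $|\nu'_a|\lesssim\om'_a\wedge(\om'+\om'_a)$. Integrating along the segment from $\psi$ to $\vp'$, we find $|\cE'(\vp')-\cE'(\psi)|\lesssim\ep^{1/4}\Lambda$.

Finally, let $\om'\to\om$. Then $A'\to A$ and $\mathrm{Ric}(\om')\to\mathrm{Ric}(\om)$. Also $x'_{t\psi}-x_{t\vp}\to0$, uniformly in $\vp$ and $t\in[0,1]$, because $|x_\vp-x_0|\leq1$. Hence $|\nu'_{t\psi}-\nu_{t\vp}|\leq o(1)(\om+\om_\vp)^2$, and $|\cE'(\psi)-\cE(\vp)|\leq o(1)\Lambda$. Altogether
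$$\cM(\vp)\geq\cM'(\vp')-o(1)\Lambda-C.$$
We may choose $\vp$ in its $T_\C$-orbit so that $J(\vp)\leq J_T(\vp)+1$. The lemma then follows from \eqref{JT}.
\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}
Necessity, and the assertion on the scalar curvature, follow from Proposition~\ref{nec}.

Assume \eqref{S}. Since $H^{2,0}(X)=0$, we can approximate $\om$ by invariant forms $\om'$ in rational classes. By Proposition~\ref{unif} and Theorem~\ref{ytd}(2), each $\cM'-c_0\delta'J'_T$ is bounded below, with $\delta'$ independent of $\om'$. Lemma~\ref{transfer} with $\eta<c_0c_1\delta'$ shows that $\cM$ is coercive. Theorem~\ref{ytd}(1) then gives an extremal metric. This proves Theorem~\ref{B}.

If $g\geq1$, then $\chi\leq0$, and $\chi<0$ on the interval of each $(-1)$-curve. Theorem~\ref{A} is thus a consequence of the following lemma.

\begin{lemma}\label{neg}
If $\chi\leq0$, $\int\chi<0$ and $F>0$ on $(0,1)$, then \eqref{S} holds.
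\end{lemma}

\begin{proof}
Both $F$ and $\Gamma[-\chi]$ lie between positive multiples of $x(1-x)$. For small $t\in(0,1)$ the function $F-t\Gamma[-\chi]$ is therefore nonnegative. Its second derivative is $(1-t)\chi-AV\leq-AV$, so it dominates $F_*$.
\end{proof}

\section{Applications to unstable parabolic structures}\label{appl}

We prove Theorem~\ref{C}. Let $\Om_0$ be an orbifold class with $F>0$. It satisfies \eqref{S} by Lemma~\ref{neg}. So do the nearby K\"ahler classes, and they are extremal by Theorem~\ref{B}. A negative value of $F$ also persists in nearby classes, and excludes extremal metrics.

For $\Om_0$, the slope $V'$ is, up to sign, the parabolic slope of the zero section, and the infinity section has the opposite parabolic slope \cite{rs,ti}. If these vanish, $\mathcal P$ is polystable. So $V'\neq0$ when $\mathcal P$ is unstable. By \eqref{ode}, every affine function $a$ satisfies
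\begin{equation}\label{mom}
\int_0^1aAV=a(0)V(0)+a(1)V(1)+\int_0^1a\chi.
\end{equation}
Suppose that $A$ is constant. Then $a=x-\frac12$ gives $A=6$, whereas $a=1$ gives $A=2+\chi^{orb}/V(\frac12)<2$. Thus $A$ is non-constant for $\Om_0$ and for the nearby classes. This proves (1).

The functions $V-V(0)$ and $\chi$ are bounded in terms of $X$ alone. As $V(0)\to\infty$, equation \eqref{mom} gives $A\to2$. Hence $F/V(0)\to x(1-x)$ in $C^1$, uniformly in the other parameters of the class. This proves (2). The argument for $F>0$ did not use the sign of $\chi$. \qed

\section{Examples}

\subsection{First example}
We prove Theorem~\ref{D}, with $g=1$ and $\ell=7$. Let $a_1,a_2,b_1,b_2$ be the rational solutions of
\begin{align*}
737a_1+2002a_2&=1200000,&829b_1+2230b_2&=2285280,\\
969a_1+1468a_2&=1392000,&1056b_1+1622b_2&=2753280.
\end{align*}
They are positive: to one decimal place, $a_1=1194.8$, $a_2=159.5$, $b_1=2408.4$ and $b_2=129.5$. Let $N$ be a common denominator.

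Take four groups of $2Na_1$, $2Na_2$, $2Nb_1$ and $2Nb_2$ marked points of weight $\frac12$ on the infinity section. Each singular fibre is $C_0+2C_1+C_2$. Assign to the four groups the intervals
$$[s,t]=[1,2],\quad[1,3],\quad[5,6],\quad[4,6],$$
and prescribe $\Om\cdot C_0=s$, $\Om\cdot C_1=(t-s)/2$ and $\Om\cdot C_2=7-t$. Choose $L$ and $\Om\cdot S_0$ so that
$$S_0^2=-N(480+2a_1+2a_2),\qquad\Om\cdot S_0=N(4800-3a_1-4a_2).$$
Then
\begin{align*}
\chi/N={}&-a_11_{[1,2]}-a_21_{[1,3]}-b_11_{[5,6]}-b_21_{[4,6]},\\
V/N={}&480(x+10)-(a_1+a_2)(1-x)_+-a_1(2-x)_+-a_2(3-x)_+\\
&-b_2(x-4)_+-b_1(x-5)_+-(b_1+b_2)(x-6)_+.
\end{align*}
We have $V(0)>577N$ and $V(7)>416N$, so $\Om$ is a rational K\"ahler class.

\begin{lemma}
For this class $A=-x/40$. The function $F$ is positive on $(0,7)$ except at $x_*=5\sqrt3-5$, where it vanishes.
\end{lemma}

\begin{proof}
Let $F_0=(x^2+10x-50)^2$, so that $F_0''=12x(x+10)$. Let $F$ be the $C^1$ solution of $F''=\chi+xV/40$ that equals $NF_0$ on $[3,4]$. We check the boundary conditions in \eqref{ode}.

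We have $F_0(0)=2500$ and $F_0'(0)=-1000$. Summing over the two left groups, the conditions at $0$ read
$$\sum a_i\Big(\frac{t^2-s^2}2+\frac{t^4+s^4}{480}\Big)=2500,\qquad\sum a_i\Big(2t+\frac{t^3+s^3}{240}\Big)=4800+1000.$$
We have $F_0(7)=4761$ and $F_0'(7)=3312$. For the two right groups put $d=7-s$ and $e=7-t$. The conditions at $7$ read
\begin{align*}
\sum b_i\Big(\frac{d^2-e^2}2+\frac{14(d^3+e^3)-d^4-e^4}{480}\Big)&=4761,\\
\sum b_i\Big(2d+\frac{21(d^2+e^2)-d^3-e^3}{240}\Big)&=8160+3312.
\end{align*}
These are the four equations defining the $a_i$ and $b_i$. So $F$ is the extremal function and $A=-x/40$.

On $[0,1]$ and $[6,7]$ we have $F''=xV/40\geq0$, so the boundary conditions make $F$ positive on $(0,1]$ and $[6,7)$. On $[2,5]$ we have $F_0''\geq288$ and $|F''/N-F_0''|\leq172$. Thus $F$ is strictly convex there, and its only zero is the double root $x_*\in(3,4)$ of $F_0$. On $[1,2]$ and $[5,6]$, the quantity $F''/N$ is at most $288-a_1-a_2<0$ and $1152-b_1-b_2<0$ respectively. So $F$ is concave on these two intervals, and positive at their endpoints.
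\end{proof}

By Proposition~\ref{nec}, $\Om$ contains no extremal metric. On the other hand $A\leq0$, so \eqref{L} gives, for every test configuration,
$$\cL\geq\int_0^7Fu''+\sum_p\int_{\partial P_p}h_p\,d\sigma\geq0.$$
Hence $\DF_T\geq\cM^\NA\geq0$.

Suppose that $\DF_T=0$. Then the central fibre is reduced. Each $h_p$ vanishes on the bottom of $P_p$, and so vanishes identically, being nonnegative and nonincreasing in $y$. The measure $u''$ is supported at $x_*$. Since the breakpoints of $u$ are rational, $u$ is affine. By Proposition~\ref{df}(5) the configuration is a product. The polarization is therefore relatively K-polystable, and Theorem~\ref{D} is proved. \qed

\subsection{Second example}\label{zero}
Let $X$ be any split surface with $g=0$, and normalize $\ell=1$. Fix a point $p$ below a marked point, whose weight has denominator $q$. Give the section $f\zeta^m$ the weight $\ord_pf$. This filtration is finitely generated, because divisors of nonnegative degree on $\P^1$ are semiample (see \cite{is}). It defines a test configuration with
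$$u=-\sum_{p'\neq p}\psi_{p'},\qquad h_p=(-y-u)_+,\qquad w_p=V,$$
and with all other $h_{p'}$ equal to zero. Thus
$$\cL=\int Fu''+\int\frac V{q_p}+\frac{V(0)^2+V(1)^2}2-\frac12\int AV^2.$$
Fix $V(0)$ so large that $F>0$ on $(0,1)$, as in Section~\ref{appl}. Let the class degenerate so that the interval of the $(-1)$-curve over $p$ fills $[0,1]$, and so does the interval of $C_0$ in every other fibre. In the limit $V$ is affine, $\chi=1+1/q$, and $\int Fu''$ tends to $0$. By \eqref{mom} with $a=V$,
$$\cL\longrightarrow\frac12\Big(\frac1q-1\Big)\int V<0.$$
Rational K\"ahler classes close to this limit have $F>0$. They are relatively K-unstable, so they contain no extremal metric \cite{ss}. Hence the hypothesis $g\geq1$ cannot be removed from Theorem~\ref{A}.

\end{document}
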